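\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MC}[1]{\mathcal{#1}}
\newcommand{\om}[1]{\operatorname{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\indf}{\operatorname{ind}^{\mathrm{f}}}
\newcommand{\su}{\mathfrak{su}}

\numberwithin{equation}{section}

\begin{document}

\title{Smooth Configurations of Spheres in K3 Surfaces and ALE Spaces}
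\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $ADE$ configuration of smoothly embedded $(-2)$-spheres in the K3 manifold is homologous to a configuration of holomorphic curves, and deduce a classification of the smooth configurations in the ALE spaces. The proof uses instantons of rank three and five. The K3 statement is false for certain exotic smooth structures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In \cite{Kronheimer89} Kronheimer attached to every finite subgroup $\Gamma\subset \om{SU}(2)$ a family of hyper-K\"{a}hler $4$-manifolds, the ALE spaces. As a smooth manifold each of them is the interior of the plumbing $P_K$ of disk bundles of Euler number $-2$ over spheres along the Dynkin graph $K$ of $\Gamma$. The boundary of $P_K$ is the binary polyhedral space $S^3/\Gamma$.

More generally, let $K=K_1\sqcup\cdots\sqcup K_r$ be a disjoint union of Dynkin graphs of type $ADE$, with corresponding groups $\Gamma_1,\dots,\Gamma_r$. A configuration of type $K$ in an oriented smooth $4$-manifold $X$ is a family of smoothly embedded oriented spheres $\Sigma_j$ of self-intersection $-2$, indexed by the vertices of $K$. We require that adjacent spheres meet transversely in one positive point and that all other pairs are disjoint. Such a configuration exists precisely when $P_K=\bigsqcup_i P_{K_i}$ has an orientation preserving smooth embedding in $X$. Collapsing the components of $P_K$ then produces an orbifold with singular points $\C^2/\Gamma_i$.

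The singularities that hyper-K\"{a}hler orbifolds can have are well understood. Helle \cite{Helle} studied the singular members $\MC{M}_\xi(Q,\delta)$, with $\xi_1=0$, of Kronheimer's family, viewed as quiver varieties over an extended Dynkin quiver $Q$. He showed that their configurations of singularities are given by the full subgraphs of the Dynkin graph, and he used this to construct hyper-K\"{a}hler bordisms between binary polyhedral spaces. For the corresponding fact about deformations of simple singularities see \cite{Slodowy}. In the compact case, Nikulin \cite{Nikulin} and Barth \cite{Barth} found the restrictions on nodes and cusps of K3 surfaces, and Shimada \cite{Shimada} determined all configurations of rational double points on them. These results rest on complex geometry. Our aim is to show that the same classifications are forced by the smooth structure alone.

We call the oriented smooth manifold underlying a K3 surface the K3 manifold. A root is an integral homology class of square $-2$. The main result is the following.

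\begin{theorem}\label{K3-Theorem}
Let $\Sigma_1,\dots,\Sigma_n$ be a configuration of type $K$ in the K3 manifold $X$.
\begin{enumerate}[label=(\arabic*)]
\item Every root in $H_2(X;\Z)$ that is a rational combination of the classes $[\Sigma_j]$ is an integral combination of them.
\item There is a complex structure on the smooth manifold $X$, making it a K3 surface, in which each class $[\Sigma_j]$ is represented by a smooth rational curve.
\end{enumerate}
In particular, $P_K$ embeds smoothly in $X$ if and only if there is a K3 surface with rational double points whose singularities are exactly of the types $K_1,\dots,K_r$.
\end{theorem}

Shimada's list is therefore also the list of $ADE$ plumbings that embed smoothly in the K3 manifold. As one consequence, every smooth configuration satisfies the orbifold Miyaoka--Yau inequality (Corollary \ref{MY-Corollary}). The theorem concerns homology classes, and we make no claim about isotopy classes of spheres.

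The result depends on the smooth structure. Proposition \ref{Exotic-Prop} gives smooth configurations violating part (1) in two manifolds homeomorphic to $X$. The theorem thus fails for locally flat spheres in $X$, and it cannot be proved by an argument that applies to all homotopy K3 surfaces.

Here is the idea of the proof. Part (2) follows from part (1) by the surjectivity of the period map. Root system theory reduces part (1) to excluding three configurations, of types $4A_1$, $3A_2$ and $2A_4$, in which a combination of the spheres is divisible by $p=2$, $3$ and $5$, respectively. Rokhlin's theorem excludes the first. In the other two cases the orbifold $\wh X$ obtained by collapsing the configuration carries a flat line bundle $\chi$ of order $p$, and we count instantons of rank $p$.

For a suitable first Chern class, stretching the necks around the configuration forces every instanton on $X$ to converge to the tautological bundle on each ALE piece. The instantons on $X$ then correspond to instantons on $\wh X$ whose isotropy at each singular point is the regular representation of $\Z/p$. Tensoring with $\chi$ preserves this isotropy and the determinant. So a group $\Z/p$, which is not visible on $X$, acts on the moduli space. Its fixed points come from line bundles on the cyclic cover of $\wh X$. They are absent for a generic metric, because in our two cases the cover has larger $b^+$ than $X$. The signed number of instantons is therefore divisible by $p$ (Theorem \ref{Divisibility-Theorem}). On the K3 manifold this number is $\pm1$.

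Our second result is a converse, in the smooth category, to the construction of bordisms in \cite{Helle}.

\begin{theorem}\label{ALE-Theorem}
Let $K_0,K_1,\dots,K_r$ be Dynkin graphs of type $ADE$, and let $Q$ be an extended Dynkin quiver of type $K_0$ with minimal imaginary root $\delta$. The following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item $K_1\sqcup\cdots\sqcup K_r$ is a full subgraph of $K_0$.
\item For some $\xi$ with $\xi_1=0$, the singularities of $\MC{M}_\xi(Q,\delta)$ are exactly of the types $K_1,\dots,K_r$.
\item The ALE space of type $K_0$ contains a smooth configuration of type $K_1\sqcup\cdots\sqcup K_r$.
\end{enumerate}
Moreover, the homology classes of the spheres in any such configuration are part of a base of the root system of $K_0$.
\end{theorem}

The equivalence of (1) and (2) is due to Helle. The new assertions are that (3) implies (1) and the final sentence.

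Several ingredients come from earlier work. Passing to the cyclic cover of a divisible configuration is the method of Nikulin and Barth; see also \cite{KeumZhang}. Instantons on orbifolds were used as a topological obstruction by Fintushel and Stern \cite{FS85}. The action of $H^1(\,\cdot\,;\Z/2)$ on $\om{SO}(3)$ moduli spaces and its fixed points are familiar from \cite{KM95} and \cite{RS04}. The tautological bundle is that of Kronheimer and Nakajima \cite{KN90}. The higher rank invariants, their analytic foundations and their value on a K3 surface are due to Kronheimer \cite{Kronheimer05}. Our contribution is the symmetry described above and the divisibility that it forces. We only need the rigid instantons on ALE spaces, and we do not prove the ADHM correspondence for singular ALE spaces proposed in \cite{Helle}.

Sections 2 and 3 fix our conventions and state the results from gauge theory that we quote. Section 4 contains the reduction to divisible configurations. The new gauge theoretic arguments begin in Section 5, where we determine the rigid instantons on the relevant ALE spaces. Section 6 provides metrics and perturbations compatible with the symmetry, and Section 7 proves the divisibility theorem. The two theorems above are proved in Sections 8 and 9.

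\section{Instantons on Orbifolds}
Throughout, an orbifold $M$ is compact, connected, oriented and $4$-dimensional, with finitely many singular points modeled on $\R^4/\Gamma$, where $\Gamma$ acts freely on $S^3$. Metrics are taken to be conformally flat near the singular points. A Hermitian orbifold bundle $E$ of rank $N$ has an isotropy representation $\rho\colon\Gamma\to \om{U}(N)$ at each singular point.

We always fix a line bundle $D$ with a connection that is flat near the singular points, together with an identification $\det E=D$. Connections on $E$ are required to induce the given connection on $D$, and isomorphisms are required to respect the identification. In particular, gauge transformations have determinant one. Let $F_A^0$ be the trace-free part of the curvature of $A$. The charge of $E$ is
\[ \kappa(E)=\frac{1}{8\pi^2}\int_M \om{tr}(F_A^0\wedge F_A^0). \]
On a manifold this equals $c_2(E)-\frac{N-1}{2N}c_1(E)^2$. The connection $A$ is an instanton if $(F_A^0)^+=0$, and in that case $\kappa(E)\geq 0$. It is reducible if it admits a parallel endomorphism that is not a scalar. The gauge equivalence classes of irreducible connections form a connected space $\MC{B}^*(E)$.

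\begin{lemma}\label{Bundle-Lemma}
Two orbifold bundles of rank $N\geq2$ with the same determinant, isomorphic isotropy representations and the same charge are isomorphic.
\end{lemma}
\begin{proof}
Choose isomorphisms near the singular points, and multiply them by scalar functions so that they respect the determinant. Since $\om{SU}(N)$ is $2$-connected, the only obstruction to extending them over $M$ lies in $\pi_3(\om{SU}(N))=\Z$. It is the difference of the charges.
\end{proof}

An instanton $A$ has a deformation complex
\[ \Omega^0(\su(E))\xrightarrow{\;d_A\;}\Omega^1(\su(E))\xrightarrow{\;d_A^+\;}\Omega^+(\su(E)) \]
with cohomology groups $H^0_A$, $H^1_A$ and $H^2_A$. We call $A$ regular if $H^2_A=0$. The index
\[ \ind A=\dim H^1_A-\dim H^0_A-\dim H^2_A \]
depends only on $E$, and we also write it as $\ind E$. On a simply connected manifold
\begin{equation}\label{Index-Formula}
\ind E=4N\kappa(E)-(N^2-1)(1+b^+).
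\end{equation}
On an orbifold there are additional terms that depend only on the isotropy representations \cite{Kawasaki}.

Suppose that one singular point has been marked, and let $\rho$ be the isotropy representation there. Let $\mathfrak{z}(\rho)\subset\su(N)$ be the centralizer of $\rho$. Evaluation at the marked point embeds $H^0_A$ in $\mathfrak z(\rho)$. We define the framed index by $\indf A=\ind A+\dim\mathfrak z(\rho)$. For a regular instanton we obtain
\begin{equation}\label{Framed-Index}
\indf A=\dim H^1_A+\dim\left(\mathfrak z(\rho)/H^0_A\right)\geq 0.
\end{equation}

\section{Higher Rank Invariants}
We use the holonomy perturbations of \cite[Section~3]{Kronheimer05}. Let $U$ be a ball in the smooth part of $M$, and let $\gamma\colon S^1\times U\to M$ be a submersion into the smooth part with $\gamma(1,x)=x$. For a complex self-dual $2$-form $\eta$ supported in $U$ put
\[ V_{\gamma,\eta}(A)(x)=\om{pr}\left(\eta(x)\otimes \om{Hol}_{\gamma(\cdot,x)}(A)\right), \]
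where $\om{pr}\colon \om{End}(E)\to\su(E)$ is the orthogonal projection. Given a countable family of maps $\gamma_\alpha$, the sums $V=\sum_\alpha V_{\gamma_\alpha,\eta_\alpha}$ with sufficiently rapidly decreasing $\eta_\alpha$ form a Banach space. A solution for $V$ is a connection satisfying
\[ (F_A^0)^++V(A)=0. \]

The following facts are proved in \cite[Section~3]{Kronheimer05}.
\begin{enumerate}[label=(\alph*)]
\item The map $V$ is smooth, and $V(A)$ is bounded pointwise by a multiple of $\|V\|$ that is independent of $A$.
\item The linearized equation differs from the unperturbed one by a compact operator. Regularity and the index of a solution are defined using this linearization.
\item Uhlenbeck's compactness theorem holds. A sequence of solutions of bounded charge, for a convergent sequence of perturbations, has a subsequence converging away from a finite set, in $L^s_1$ for all $s<\infty$, to a solution of the limiting equation. The charge lost at a smooth point is a non-negative integer.
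\end{enumerate}

Let $X$ be a closed simply connected $4$-manifold with $b^+\geq 2$. Let $E$ be a bundle of rank $N$ with $\ind E=0$, such that $c_1(E)$ takes a value prime to $N$ on some homology class. We call a pair $(g,V)$, consisting of a metric and a perturbation, admissible if the following conditions hold for bundles of rank $N$ with determinant $\det E$.
\begin{enumerate}[label=(\roman*)]
\item For $0\leq t\leq 1$ there is no reducible solution for $tV$ of charge at most $\kappa(E)$.
\item There is no solution for $V$ of charge less than $\kappa(E)$.
\item Every solution for $V$ on $E$ is regular.
\end{enumerate}

\begin{theorem}\cite{Kronheimer05}\label{Invariant-Theorem}
The determinant line of the deformation complex is trivial over $\MC{B}^*(E)$. Fix an orientation of it. For an admissible pair the moduli space of solutions on $E$ is finite, and its signed cardinality $q(X,E)$ is independent of the pair.
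\end{theorem}

In \cite{Kronheimer05} the perturbation is taken to be small in order to avoid reducibles. Condition (i) serves the same purpose, since it allows us to join $V$ to a small perturbation by a generic path without reducibles. The next calculation is also due to Kronheimer, and we recall the argument.

\begin{proposition}\label{K3-Invariant}
Let $X$ be the K3 manifold and let $p$ be an odd prime. Suppose that $w\in H^2(X;\Z)$ satisfies $w^2\equiv-2 \pmod p$. Then there is a bundle $E$ of rank $p$ with $c_1(E)=w$ and $\ind E=0$, and $q(X,E)=\pm1$.
\end{proposition}
\begin{proof}
By \eqref{Index-Formula} we need $\kappa(E)=p-1/p$, that is,
\[ c_2(E)=p+\frac1p\left((p-1)\frac{w^2}{2}-1\right). \]
This is an integer by the assumption on $w$.

Tensoring with a line bundle does not change the moduli space, so we may assume that $w$ is primitive and that $w^2>0$. Give $X$ a complex structure whose Picard group is generated by $w$, with $w$ ample, and choose a K\"ahler metric in this class. Instantons correspond to polystable bundles \cite{Donaldson85}. Since $w$ generates the Picard group, every semistable sheaf with first Chern class $w$ is slope stable. In particular there are no reducibles.

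The Mukai vector of a sheaf of rank $p$ and charge $\kappa$ has square $2p\kappa-2p^2$, which is $-2$ for $\kappa=\kappa(E)$. A stable sheaf has Mukai square at least $-2$, so there are no instantons of smaller charge. By the theorems of Mukai and Kuleshov there is exactly one stable sheaf with the Mukai vector of $E$, and it is locally free and unobstructed \cite[Chapter~10]{Huybrechts}. So $(g,0)$ is admissible and the moduli space is one point.
\end{proof}

Finally, we state the form of the neck stretching theorem that we need. Suppose that $X$ is obtained from orbifolds $\wh X,\wh Z_1,\dots,\wh Z_k$ by removing cones around their singular points and inserting necks $[-T,T]\times S^3/\Gamma_i$. Here $\wh X$ has $k$ singular points, and each $\wh Z_i$ has one, which is marked. Write $g_T$ for the resulting metric. Let $D$ be flat on the necks. Let $V$ be a perturbation whose loops lie in a fixed compact part $X_0$ of the smooth locus of $\wh X$, disjoint from the necks. We regard a cylinder $\R\times S^3/\Gamma_i$ conformally as $S^4/\Gamma_i$, and we mark the singular point facing $\wh X$.

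\begin{theorem}\label{Gluing-Theorem}
In this situation the following holds.
\begin{enumerate}[label=(\alph*)]
\item Consider a sequence of solutions on a bundle $E$ for $(g_{T_n},t_nV)$, where $T_n\to\infty$ and $t_n\to t$. A subsequence converges, away from finitely many points, to a solution $A$ on $\wh X$ for $tV$, instantons $B_i$ on the $\wh Z_i$, and finite chains of non-flat instantons $C$ on the cylinders. Their isotropy representations match, their charges add up to $\kappa(E)-m$ for an integer $m\geq0$, and
\begin{equation}\label{Index-Sum}
\ind E=\ind A+\sum_i\indf B_i+\sum_C\indf C+4Nm.
\end{equation}
There is no bubbling if $m=0$. The same holds, without the $B_i$, for a sequence of solutions on $\wh X$.
\item Let $A$ be an irreducible regular solution for $V$ of index zero on a bundle $\wh E$ over $\wh X$. Let the $B_i$ be regular instantons with matching isotropy $\rho_i$. Assume that $H^1_{B_i}=0$ and that the stabilizer of $B_i$ is the full centralizer of $\rho_i$ in $\om{SU}(N)$. Then for large $T$ there is exactly one solution near $(A,B_1,\dots,B_k)$, up to gauge, and it is regular. For fixed $B_i$, gluing identifies the determinant line over any compact subset of $\MC{B}^*(\wh E)$ with the pull-back of the determinant line on $X$, compatibly with the signs of the solutions.
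\end{enumerate}
\end{theorem}

This is the standard gluing theory along a $3$-manifold whose flat connections are nondegenerate, as they are when the fundamental group is finite. See \cite[Sections~7.1--7.3]{DK90} and \cite[Chapters~3--5]{Donaldson02}, where the arguments are written for rank two but do not depend on the rank, and see \cite{DaemiXie} for the group $\om{U}(N)$. The perturbation involves only $X_0$ and enters as a smooth term of lower order. The hypothesis on the stabilizers in (b) says that there is no gluing parameter.

\section{Root Systems and Divisible Configurations}
In this section $X$ is simply connected. A configuration spans a sublattice $\Lambda\subset H_2(X;\Z)$. It is the negative definite root lattice of $K$, and the spheres form a base of its root system. We write $|x|^2=-x\cdot x$ on $\Lambda_\Q=\Lambda\otimes\Q$.

A chain of type $A_{p-1}$ has fundamental weights $\varpi_1,\dots,\varpi_{p-1}\in\Lambda_\Q$. They represent the nonzero elements of $\Lambda^*/\Lambda\cong\Z/p$, and $|\varpi_a|^2=a(p-a)/p$.

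\begin{definition}\label{Divisible-Def}
Let $p$ be a prime. A configuration of type $kA_{p-1}$, with $k\geq1$, is $p$-divisible if one can choose a fundamental weight $\varpi^{(i)}$ of each of the $k$ chains such that $\sum_i\varpi^{(i)}$ belongs to $H_2(X;\Z)$.
\end{definition}

\begin{lemma}\label{Reduction-Lemma}
Suppose that $X$ has even intersection form and that some root in $H_2(X;\Z)\cap\Lambda_\Q$ does not belong to $\Lambda$. Then some of the spheres form a $p$-divisible configuration of type $kA_{p-1}$ for which $\sum_i\varpi^{(i)}$ is a root, and
\[ (p,k)\in\{(2,4),(3,3),(5,2)\}. \]
\end{lemma}
\begin{proof}
The roots in $H_2(X;\Z)\cap\Lambda_\Q$ form a simply laced root system. The roots of $\Lambda$ form a proper closed subsystem $\Phi$ of the same rank. Choose a closed subsystem $\Phi'$ that is minimal among those properly containing $\Phi$. By the theorem of Borel and de Siebenthal \cite{BdS}, the index of $\Lambda$ in the lattice spanned by $\Phi'$ is a prime $p\in\{2,3,5\}$. Hence there is a root $\alpha\notin\Lambda$ with $p\alpha\in\Lambda$.

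We claim that, for each irreducible summand of $\Lambda$, every class of order $p$ in its discriminant group has a shortest representative of the form $\sum\varpi^{(i)}$. Here the sum runs over pairwise non-adjacent subchains of type $A_{p-1}$. The shortest norms are listed in \cite[Chapter~4]{ConwaySloane}, and the representatives are as follows.
\begin{itemize}
\item In $A_{pm-1}$, delete every $p$-th vertex and take $\varpi_a$ on each of the $m$ remaining chains. This represents the class $am$ and has norm $ma(p-a)/p$.
\item In $D_n$, half the sum of the two fork vertices represents the vector class and has norm $1$. For even $n$, half the sum of the vertices $1,3,\dots,n-3$ and of one fork vertex represents a spinor class and has norm $n/4$.
\item In $E_6$, number the vertices of the long chain from $1$ to $5$. The two nonzero classes are represented by $\frac13(\Sigma_1+2\Sigma_2+\Sigma_4+2\Sigma_5)$ and $\frac13(2\Sigma_1+\Sigma_2+2\Sigma_4+\Sigma_5)$, of norm $4/3$.
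\item In $E_7$, take half the sum of the vertex on the shortest arm and of the first and last vertices on the longest arm. This has norm $3/2$.
\end{itemize}

Consequently $\alpha+\Lambda$ has a shortest element $\alpha'=\sum_{i=1}^k\varpi^{(i)}$ of this form. It is a nonzero integral class with $|\alpha'|^2\leq2$, so it is a root. For $p=2$ and $p=3$ the summands have norms $1/2$ and $2/3$, which gives $k=4$ and $k=3$. For $p=5$ they have norms $4/5$ or $6/5$, which gives $k=2$.
\end{proof}

Consider a $p$-divisible configuration in a closed manifold $X$. Let $P_1,\dots,P_k$ be the plumbings around its chains, let $X_0$ be the complement of their interiors, and let $\wh X$ be the orbifold obtained by attaching cones to $X_0$. With coefficients in $\Z/p$ there is an exact sequence
\[ 0\to H^1(X_0)\to \bigoplus_i H_2(P_i)\to H_2(X). \]
The element $\sum_i p\varpi^{(i)}$ of the middle group maps to zero and has a nonzero component in every summand. It therefore comes from a class in $H^1(X_0;\Z/p)$ that is nonzero on every $\partial P_i$.

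This class defines a flat orbifold line bundle $\chi$ on $\wh X$ of order $p$, with nontrivial isotropy at every singular point. It also defines a cyclic cover
\[ \pi\colon\wt X\to\wh X, \]
where $\wt X$ is a closed connected smooth manifold on which $\Z/p$ acts with $k$ fixed points.

\begin{lemma}\label{Rokhlin-Lemma}
A $2$-divisible configuration of type $kA_1$ in a closed spin manifold has $k\equiv0\pmod 8$.
\end{lemma}
\begin{proof}
The manifold $\R P^3$ has two spin structures, with Rokhlin invariants $-1$ and $+1$. They extend over the disk bundles of Euler number $-2$ and $+2$, respectively. Twist the spin structure on $X_0$ by $\chi$. This changes it on every boundary component, so we may fill in $k$ disk bundles of Euler number $+2$ and obtain a closed spin manifold of signature $\sigma(X)+2k$. By Rokhlin's theorem both this number and $\sigma(X)$ are divisible by $16$.
\end{proof}

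\begin{lemma}\label{Cover-Lemma}
The cover satisfies
\[ 1-b_1(\wt X)+b^+(\wt X)=p\,(1+b^+(X))-\frac{k(p^2-1)}{6}. \]
\end{lemma}
\begin{proof}
The Euler characteristic of $X_0$ is $e(X)-kp$, so $e(\wt X)=p\,e(X)-k(p^2-1)$. At each fixed point the action is conjugate to that of a subgroup of $\om{SU}(2)$. The $G$-signature theorem \cite{AS68} therefore gives
\[ p\,\sigma(\wh X)=\sigma(\wt X)+k\sum_{j=1}^{p-1}\cot^2\frac{\pi j}{p}=\sigma(\wt X)+\frac{k(p-1)(p-2)}{3}. \]
Since $\sigma(\wh X)=\sigma(X)+k(p-1)$, we find $\sigma(\wt X)=p\,\sigma(X)+\frac23k(p^2-1)$. Now use the identity $1-b_1+b^+=\frac12(e+\sigma)$.
\end{proof}

\section{Rigid Instantons on ALE Spaces}
Let $Z$ be the ALE space of type $A_{p-1}$, with spheres $\Sigma_1,\dots,\Sigma_{p-1}$. Its hyper-K\"ahler metric has $W^+=0$ and scalar curvature $s=0$, and it differs from the flat metric by $O(r^{-4})$ at infinity, with corresponding decay of the derivatives \cite{Kronheimer89}. Interpolate between the two metrics on the annulus $R\leq r\leq 2R$. The resulting metric is flat outside a compact set, so $Z$ has a conformal compactification $\wh Z$, an orbifold with one singular point. We fix $R$ so large that the next lemma holds.

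\begin{lemma}\label{Regularity-Lemma}
If $R$ is large, every instanton on $\wh Z$ is regular, and the group $H^2$ vanishes for every anti-self-dual line bundle on $\wh Z$. Every non-flat instanton $C$ on $S^4/\Gamma$ satisfies $\indf C\geq1$.
\end{lemma}
\begin{proof}
An element $\phi$ of $H^2$ is a covariantly closed self-dual form. This condition is conformally invariant, and $|\phi|=O(r^{-4})$ on $Z$. The Weitzenb\"ock formula, followed by the inequalities of H\"older, Sobolev and Kato, gives
\[ \|\nabla\phi\|_{L^2}^2=\int_Z\left\langle 2W^+\phi-\frac s3\phi,\phi\right\rangle\leq c\left(\|W^+\|_{L^2}+\|s\|_{L^2}\right)\|\nabla\phi\|_{L^2}^2. \]
The constant $c$ is independent of the connection and of large $R$, and the expression in parentheses is $O(R^{-4})$. So for large $R$ the form $\phi$ is parallel, and hence zero.

The same argument on $\R^4/\Gamma$ shows that instantons on $S^4/\Gamma$ are regular. A non-flat instanton $C$ is not isolated in its moduli space, because its energy density is not invariant under dilations. Thus $H^1_C\neq0$, and \eqref{Framed-Index} gives $\indf C\geq 1$.
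\end{proof}

For $0\leq a\leq p-1$, let $L_a$ be the line bundle on $Z$ with $c_1(L_a)\cdot\Sigma_j=\delta_{aj}$. These are the tautological line bundles of \cite{KN90}. Their isotropy characters at infinity are given by the classes of $c_1(L_a)$ in $H^2(S^3/(\Z/p);\Z)\cong\Z/p$, and are therefore pairwise distinct.

Fix a determinant $D$ of degree one on every $\Sigma_j$. Since $Z$ is simply connected and negative definite, there is up to gauge a unique instanton on $L_0\oplus\cdots\oplus L_{p-1}$ that preserves the splitting. We denote it by $\MC{R}$. Its isotropy representation is the regular representation of $\Z/p$. Its stabilizer is the maximal torus of $\om{SU}(p)$, which is the full centralizer of this representation.

\begin{proposition}\label{Rigid-Prop}
Let $B$ be an instanton of rank $p$ on $\wh Z$ with determinant $D$. If $\indf B=0$, then $H^1_B=0$ and $B\cong\MC{R}$.
\end{proposition}
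\begin{proof}
By Lemma \ref{Regularity-Lemma} and \eqref{Framed-Index} we have $H^1_B=0$ and $H^0_B=\mathfrak z(\rho)$. The isotropy group is abelian, so $\mathfrak z(\rho)$ contains a Cartan subalgebra. Hence $B$ splits as a sum of $p$ line bundles. Let $x_0,\dots,x_{p-1}\in H^2(Z;\Z)$ be their first Chern classes. We identify $H^2(Z;\Z)$ with the dual $\Lambda^*$ of the root lattice $\Lambda=H_2(Z;\Z)$.

Every $x\in\Lambda^*$ is the class of an anti-self-dual line bundle on $\wh Z$. Let $n(x)$ be the complex framed index of the deformation complex with coefficients in this line bundle. As in \eqref{Framed-Index}, Lemma \ref{Regularity-Lemma} gives $n(x)\geq0$ for all $x$. By the index theorem, $n(x)-|x|^2$ depends only on the isotropy, that is, on the coset $x+\Lambda$. So if $n(x)=0$, then $x$ is a shortest element of its coset. Comparing $x$ with $x\pm\beta$, we find in that case
\[ |x\cdot\beta|\leq1\quad\text{for every root }\beta. \]

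Since $0=\indf B=2\sum_{a<b}n(x_a-x_b)$, this applies to every difference $x_a-x_b$. Let $\beta$ be a positive root. The $p$ integers $x_a\cdot\beta$ differ from one another by at most one. Their sum is $c_1(D)\cdot\beta$, which is the height of $\beta$ and lies between $1$ and $p-1$. It follows that each of them is $0$ or $1$.

Apply this to the simple roots and to the highest root $\Sigma_1+\cdots+\Sigma_{p-1}$. We see that each $x_a$ is one of the classes $c_1(L_b)$. As $\sum_ax_a$ has degree one on every sphere, each of these classes occurs exactly once.
\end{proof}

\section{Irreducibility on the Cyclic Cover}
In this section and the next we work under the following assumptions. The manifold $X$ is closed and simply connected with $b^+(X)\geq2$, the prime $p$ is odd, and $X$ contains a $p$-divisible configuration of type $kA_{p-1}$ whose cover satisfies
\begin{equation}\label{Cover-Assumption}
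b^+(\wt X)>b^+(X).
\end{equation}
Denote the spheres of the $i$-th chain by $\Sigma_{i,1},\dots,\Sigma_{i,p-1}$ and put
\[ \nu=\sum_{i=1}^k\sum_{j=1}^{p-1}\frac{j(p-j)}{2}\,\Sigma_{i,j}\in\Lambda. \]
Then $\nu\cdot\Sigma_{i,j}=-1$ for all $i,j$, and $\nu^2=-kp(p^2-1)/12$. We fix a line bundle $D$ on $X$ such that, under Poincar\'e duality,
\begin{equation}\label{Determinant-Assumption}
c_1(D)=u-\nu,\qquad u\in\Lambda^\perp,\qquad u^2\not\equiv0\pmod p.
\end{equation}
Thus $D$ has degree one on every sphere of the configuration. A connection on $D$ that is flat near $\partial X_0$ defines an orbifold line bundle on $\wh X$, again denoted by $D$. Its rational first Chern class is $u\in\Lambda^\perp\otimes\Q=H^2(\wh X;\Q)$. The class $u$ is represented by a surface in $X_0$, since it is orthogonal to $\Lambda$. All bundles on $\wh X$ below have rank $p$ and determinant $D$.

\begin{proposition}\label{Metric-Prop}
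There is a metric on $\wh X$, flat on a neighborhood of the closure of $\wh X-X_0$, for which every instanton pulls back to an irreducible connection on $\wt X$.
\end{proposition}
\begin{proof}
We proceed in three steps.

\textbf{Step 1}: Choice of the metric. For a character $\psi$ of $\Z/p$, let $H^2_\psi$ be the corresponding isotypic part of $H^2(\wt X;\C)$, and let $b^+_\psi$ be the dimension of its self-dual part. For the trivial character this dimension is $b^+(X)>0$. By \eqref{Cover-Assumption} there is also a nontrivial character $\psi_0$ with $b^+_{\psi_0}>0$.

Start with a metric that is flat near the cones, and vary it only inside a fixed ball in the interior of $X_0$. Suppose that $b^+_\psi>0$ and $0\neq\beta\in H^2_\psi$. The metrics for which the harmonic representative of $\beta$ is anti-self-dual form a closed set. We claim that this set has empty interior.

Take a metric in the set and a nonzero self-dual harmonic form $\eta$ in $H^2_\psi$. We view $\beta$ and $\eta$ as forms on $\wh X$ with values in a flat line bundle. Deform the conformal structure so that the anti-self-dual forms become the graph of $tm$, where $m\colon\Lambda^-\to\Lambda^+$ is a real bundle map supported in the ball. If $\beta$ remained anti-self-dual, differentiation at $t=0$ would give $m\beta=d^+a$ for some $1$-form $a$. This would imply
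\[ \int\langle m\beta,\eta\rangle=0. \]
By unique continuation, $\beta$ and $\eta$ are both nonzero at some point of the ball. At that point $m\mapsto\langle m\beta,\eta\rangle$ is nonzero on complex maps $m$, and hence also on real ones. So the integral is nonzero for a suitable $m$, which proves the claim.

By Baire's theorem we can now fix a metric with the following property. For $\psi=1$ and $\psi=\psi_0$, no nonzero class in $H^2_\psi$ that is the projection of a rational class is anti-self-dual.

\textbf{Step 2}: Instantons on $\wh X$ are irreducible. Suppose that an instanton has a parallel summand $E_1$ of rank $r$ with $0<r<p$. Then the rational class $c_1(E_1)/r-u/p$ is anti-self-dual. Its value on a surface in $X_0$ representing $u$ has the form $l/r-u^2/p$ with $l\in\Z$. This is nonzero by \eqref{Determinant-Assumption}, contradicting Step 1.

\textbf{Step 3}: Their pull-backs are irreducible. Let $A$ be an instanton on $\wh E$, and suppose that $\pi^*A$ is reducible. The group $\Z/p$ acts on the algebra of parallel endomorphisms of $\pi^*\wh E$, and by Step 2 its invariants are scalars. So there is a nonzero parallel endomorphism $\phi$ that transforms by a nontrivial character. The product $\phi^*\phi$ is invariant, so $\phi$ is a multiple of a unitary map. Its spectrum is preserved by multiplication with the $p$-th roots of unity. Since the rank is $p$, the eigenbundles of $\phi$ are $p$ line bundles, and they are permuted cyclically by the deck group. Let $L$ be one of them.

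The rational class $\beta=c_1(L)-\frac1p\pi^*u$ is anti-self-dual, and the sum of its translates is zero. If $\beta$ were zero, we would have
\[ p^2c_1(L)^2=(\pi^*u)^2=p\,u^2. \]
Here $c_1(L)^2$ is an integer because $\wt X$ is a closed manifold, so this contradicts \eqref{Determinant-Assumption}. Therefore $\beta$ has a nonzero component in $H^2_\psi$ for some nontrivial $\psi$. The nontrivial characters are Galois conjugate and $\beta$ is rational, so its component in $H^2_{\psi_0}$ is nonzero as well. This component is anti-self-dual, which contradicts Step 1.
\end{proof}

We fix this metric. To obtain perturbations that are compatible with the symmetry, we only use loops on which $\chi$ has trivial holonomy. More precisely, choose a countable family of maps $\gamma_\alpha$ into the interior of $X_0$, consisting of such loops. We require that for every interior point $x$ the loops $\gamma_\alpha(\cdot,x)$ are $C^1$-dense among the loops at $x$ in the interior of $X_0$ with trivial $\chi$-holonomy. Let $\MC{W}$ be the resulting Banach space of perturbations. The connections $A$ and $A\otimes\chi$ have the same holonomy along all these loops, so
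\begin{equation}\label{Invariance}
V(A\otimes\chi)=V(A)\qquad\text{for all }V\in\MC{W}.
\end{equation}

\begin{proposition}\label{Transversality-Prop}
For every $\kappa$ there exists $V\in\MC{W}$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item For $0\leq t\leq1$, every solution for $tV$ on $\wh X$ of charge at most $\kappa$ pulls back to an irreducible connection on $\pi^{-1}(X_0)$.
\item Every solution for $V$ on $\wh X$ of charge at most $\kappa$ is regular.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that (1) holds for all sufficiently small $V$. Otherwise there are $V_n\to0$ and solutions $A_n$ of charge at most $\kappa$ whose pull-backs have trace-free parallel endomorphisms of norm one over $\pi^{-1}(X_0)$. A subsequence converges away from a finite set to an instanton $A$, and the endomorphisms converge to a nonzero trace-free parallel endomorphism of $\pi^*A$. This extends over the finite set. It also extends over the balls that make up $\wt X-\pi^{-1}(X_0)$, because the metric is flat near them and an instanton is then real analytic in a suitable gauge. This contradicts Proposition \ref{Metric-Prop}.

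For (2), we show that the equation is cut out transversely on the space of pairs $(A,V)$ with $V$ small. Let $\phi$ be orthogonal to the image of its linearization, and let $x$ be an interior point of $X_0$. By (1), the holonomies of $A$ along the loops at $x$ with trivial $\chi$-holonomy form an irreducible group of matrices. By Burnside's theorem they span $\om{End}(\wh E_x)$ over $\C$, and by density so do the holonomies along the loops $\gamma_\alpha(\cdot,x)$. Varying the forms $\eta_\alpha$, we conclude that $\phi$ vanishes on $X_0$.

The derivative of $V$ takes values in forms supported in $X_0$. Hence $\phi$ is orthogonal to the image of $d_A^+$, that is, $d_A^*\phi=0$. By unique continuation $\phi=0$ everywhere. There are only countably many bundles to consider, so the Sard--Smale theorem provides a small $V$ satisfying (2).
\end{proof}

\section{The Divisibility Theorem}
We can now prove the main gauge theoretic result.

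\begin{theorem}\label{Divisibility-Theorem}
Let $X$ be a closed simply connected $4$-manifold with $b^+(X)\geq2$, and let $p$ be an odd prime. Suppose that $X$ contains a $p$-divisible configuration with $b^+(\wt X)>b^+(X)$. Let $E$ be a bundle of rank $p$ and index zero whose determinant satisfies \eqref{Determinant-Assumption}. Then
\[ q(X,E)\equiv0\pmod p. \]
\end{theorem}
\begin{proof}
The invariant is defined, since $c_1(E)\cdot u=u^2$ is prime to $p$. We view $X$ as obtained from $\wh X$ and $k$ copies of $\wh Z$. We use the metrics chosen in Sections 5 and 6, and a perturbation $V$ as in Proposition \ref{Transversality-Prop} for $\kappa=\kappa(E)$. The argument has four steps.

\textbf{Step 1}: Limits of solutions. Consider a sequence of solutions for $(g_{T_n},V)$ with $T_n\to\infty$, on a bundle $E'$ with determinant $D$ and $\kappa(E')\leq\kappa(E)$. Pass to a limit as in Theorem \ref{Gluing-Theorem}(a). The instantons $B_i$ and $C$ have non-negative charge, so $A$ has charge at most $\kappa(E)$. Hence $A$ is irreducible and regular, and $\ind A\geq0$. By Lemma \ref{Regularity-Lemma} and \eqref{Framed-Index} we have $\indf B_i\geq0$ and $\indf C\geq1$. On the other hand, $\ind E'\leq0$.

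Formula \eqref{Index-Sum} now shows that $\ind E'=0$, so that $E'\cong E$. It also shows that there are no bubbles and no instantons on the cylinders, and that $\ind A=\indf B_i=0$. By Proposition \ref{Rigid-Prop} every $B_i$ is isomorphic to $\MC{R}$. Therefore $A$ lives on a bundle $\wh E$ whose isotropy at every singular point is the regular representation and whose charge is $\kappa(E)-k\,\kappa(\MC{R})$. By Lemma \ref{Bundle-Lemma} this determines $\wh E$.

\textbf{Step 2}: Comparison of the moduli spaces. For large $T$, the pair $(g_T,V)$ satisfies condition (ii) in the definition of admissibility, by Step 1. It also satisfies (i). Indeed, a sequence of reducible solutions for $(g_{T_n},t_nV)$ would have a limit on $\wh X$ that is reducible over $X_0$, contrary to Proposition \ref{Transversality-Prop}(1).

If there are no solutions on $E$ for some large $T$, then $q(X,E)=0$ and we are done. Otherwise Step 1 shows that $\ind\wh E=\indf\MC{R}=0$. Let $\wh{\MC{M}}$ be the moduli space of solutions for $V$ on $\wh E$. It consists of irreducible regular solutions of index zero. It is compact, since by \eqref{Index-Sum} any loss of charge would produce a regular irreducible solution of negative index. So $\wh{\MC{M}}$ is finite.

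The instanton $\MC{R}$ satisfies the hypotheses of Theorem \ref{Gluing-Theorem}(b). That theorem and Step 1 show that, for large $T$, gluing is a bijection from $\wh{\MC{M}}$ onto the moduli space of solutions on $E$, and that these solutions are regular. Thus $(g_T,V)$ is admissible.

Every loop in $\MC{B}^*(\wh E)$ can be glued to a loop in $\MC{B}^*(E)$, so the determinant line over $\MC{B}^*(\wh E)$ is orientable. Fix an orientation. Applying Theorem \ref{Gluing-Theorem}(b) to a compact connected set containing $\wh{\MC{M}}$, we find that the signed cardinality of $\wh{\MC{M}}$ is $\pm q(X,E)$.

\textbf{Step 3}: The symmetry. Since $\chi^{p}$ is trivial and $\wh E$ has rank $p$, the bundle $\wh E\otimes\chi$ has determinant $D$. It has the same charge as $\wh E$. Its isotropy representations are again regular, since the regular representation is unchanged by tensoring with a character. By Lemma \ref{Bundle-Lemma} we have $\wh E\otimes\chi\cong\wh E$. Therefore
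\[ [A]\longmapsto[A\otimes\chi] \]
defines an action of $\Z/p$ on $\MC{B}^*(\wh E)$.

The connections $A$ and $A\otimes\chi$ induce the same connection on the adjoint bundle. Together with \eqref{Invariance}, this shows that the action preserves $\wh{\MC{M}}$ and identifies the linearized equations. In particular it lifts to the determinant line. The two orientations of this line over the connected space $\MC{B}^*(\wh E)$ cannot be exchanged by a group of odd order. So the action preserves the signs of the points of $\wh{\MC{M}}$.

\textbf{Step 4}: The action on $\wh{\MC{M}}$ is free. Since $p$ is prime, it suffices to exclude fixed points. A fixed point gives a parallel isomorphism $\wh E\to\wh E\otimes\chi$. Its pull-back is a nonzero parallel endomorphism of $\pi^*\wh E$ that transforms by a nontrivial character of the deck group. Such an endomorphism is not a scalar, which contradicts Proposition \ref{Transversality-Prop}(1).

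Thus $\wh{\MC{M}}$ is a union of orbits, each consisting of $p$ points of the same sign, and $q(X,E)$ is divisible by $p$.
\end{proof}

\section{K3 Surfaces and the Proof of Theorem \ref{K3-Theorem}}

\begin{proof}[Proof of Theorem \ref{K3-Theorem}]
Suppose that (1) fails. By Lemmas \ref{Reduction-Lemma} and \ref{Rokhlin-Lemma}, $X$ contains a $p$-divisible configuration of type $kA_{p-1}$ with $(p,k)=(3,3)$ or $(5,2)$. For this part of the proof let $\Lambda$ be the lattice spanned by that configuration. In both cases $k(p+1)=12$, so Lemma \ref{Cover-Lemma} gives
\[ b^+(\wt X)\geq 4p-2(p-1)-1=2p+1>3=b^+(X). \]

The lattice $\Lambda^\perp$ has rank at least $14$. Its discriminant group is isomorphic to that of the primitive closure of $\Lambda$, and so has at most $k\leq3$ generators. The reduction of its quadratic form modulo $p$ therefore has rank at least $11$, and it represents every element of $\Z/p$. Choose $u\in\Lambda^\perp$ with $u^2\equiv-2\pmod p$, and put $w=u-\nu$. Then
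\[ w^2=u^2-p(p-1)\equiv-2\pmod p. \]
By Proposition \ref{K3-Invariant} there is a bundle $E$ of rank $p$ and index zero with $c_1(E)=w$ and $q(X,E)=\pm1$. By Theorem \ref{Divisibility-Theorem}, $q(X,E)$ is divisible by $p$. This contradiction proves (1).

For (2), let $\Lambda$ be spanned by the whole configuration, and let $\overline\Lambda$ be its primitive closure. The lattice $\Lambda^\perp$ has signature $(3,19-n)$. Choose a very general $\Omega\in\Lambda^\perp\otimes\C$ with $\Omega^2=0$ and $\Omega\cdot\overline\Omega>0$. The integral classes orthogonal to $\Omega$ are then exactly those in $\overline\Lambda$. Choose a real class $\omega_0\in\Lambda^\perp\otimes\R$ orthogonal to $\Omega$ with $\omega_0^2>0$. Adding a small element of $\Lambda\otimes\R$, we obtain a class $\omega$ with
\[ \omega\cdot\Omega=0,\qquad\omega^2>0,\qquad\omega\cdot\Sigma_j>0\ \text{ for all }j. \]
By (1), the roots of $\overline\Lambda$ are those of $\Lambda$. So $\omega$ is orthogonal to none of them.

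By the surjectivity of the refined period map \cite[Chapter~VIII]{BHPV}, there is a K3 surface $S$ and an isometry $H^2(S;\Z)\cong H^2(X;\Z)$ under which $\Omega$ is the period and $\omega$ is a K\"ahler class. The Picard lattice of $S$ is $\overline\Lambda$, which is negative definite. Hence every irreducible curve on $S$ is a smooth rational curve whose class is a root, and this root is positive since it has positive degree with respect to $\omega$. By the Riemann--Roch theorem each class $[\Sigma_j]$ is effective. A simple root is not a sum of two or more positive roots, so $[\Sigma_j]$ is the class of an irreducible curve.

Every isometry of the K3 lattice is, up to sign, induced by a diffeomorphism \cite{Borcea}. We can therefore transport the complex structure of $S$ to $X$ so that either all the classes $[\Sigma_j]$ or all their negatives are represented by smooth rational curves. In the second case we pass to the conjugate complex structure. This proves (2).

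Contracting these curves gives a K3 surface with rational double points of the types $K_1,\dots,K_r$. Conversely, the exceptional curves in the minimal resolution of such a surface form a smooth configuration of type $K$.
\end{proof}

\begin{corollary}\label{MY-Corollary}
Suppose that $P_{K_1},\dots,P_{K_r}$ embed smoothly and disjointly in the K3 manifold, and let $n_i$ be the number of vertices of $K_i$. Then
\[ \sum_{i=1}^r\left(n_i+1-\frac{1}{|\Gamma_i|}\right)\leq24. \]
\end{corollary}
\begin{proof}
The singular K3 surface provided by Theorem \ref{K3-Theorem} carries a Ricci-flat K\"ahler orbifold metric \cite{KobayashiTodorov}. Its orbifold Euler characteristic is $24$ minus the left hand side. By the Gauss--Bonnet formula it is a positive multiple of the squared $L^2$ norm of the curvature.
\end{proof}

\begin{example}
There is no smooth configuration of type $E_8\sqcup5A_2$ in the K3 manifold. Indeed, the orthogonal complement of such a configuration has rank $4$, while $\Lambda^*/\Lambda=(\Z/3)^5$ needs five generators. So $\Lambda$ is not primitive. A nonzero element of $\overline\Lambda/\Lambda$ that involves $m$ of the five chains has a representative of norm $2m/3$. This must be an even integer, so $m=3$, and the representative is a root outside $\Lambda$.

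The lattice $\Lambda$ does embed in the K3 lattice. To see this, embed $4A_2$ in one $E_8$ summand and the last $A_2$ in the sum of the hyperbolic planes. Moreover, the discriminant of $\Lambda$ is odd, so Lemma \ref{Rokhlin-Lemma} gives no obstruction, and the inequality of Corollary \ref{MY-Corollary} is satisfied.
\end{example}

We finish this section by showing that the smooth structure is essential.

\begin{proposition}\label{Exotic-Prop}
There are smooth manifolds $X_3$ and $X_5$, homeomorphic to the K3 manifold, containing configurations of types $3A_2$ and $2A_4$, respectively, for which Theorem \ref{K3-Theorem}(1) fails. Consequently the K3 manifold contains locally flat configurations of these types that are not homologous to any smooth configuration.
\end{proposition}
\begin{proof}
Take an elliptic K3 surface with a fiber of type $\wt E_6$ if $p=3$, and of type $\wt E_8$ if $p=5$. The class of this fiber is $F=\sum_j\delta_j\Sigma_j$, where $\delta$ is the minimal imaginary root of the extended Dynkin graph. Let $X_p$ be obtained by a logarithmic transformation of order $p$ along a smooth fiber. As $p$ is odd, $X_p$ is homotopy equivalent to the K3 manifold \cite{Kodaira}, and hence homeomorphic to it \cite{Freedman}.

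The singular fiber survives in $X_p$, and $F=pF'$, where $F'$ is the class of the multiple fiber. There is a unique vertex $l$ with $\delta_l=p$, and deleting it leaves a configuration of type $3A_2$ or $2A_4$. The class
\[ F'-\Sigma_l=\frac1p\sum_{j\neq l}\delta_j\Sigma_j \]
is a root. It is not an integral combination of the remaining spheres, because some $\delta_j$ equals $1$. The last assertion follows by transporting the configuration with a homeomorphism and applying Theorem \ref{K3-Theorem}(1).
\end{proof}

\section{ALE Spaces and the Proof of Theorem \ref{ALE-Theorem}}

\begin{proof}[Proof of Theorem \ref{ALE-Theorem}]
The equivalence of (1) and (2) is proved in \cite[Theorem~1.1 and Section~8]{Helle}. A full subgraph of $K_0$ determines a subconfiguration of the spheres in $P_{K_0}$, so (1) implies (3). It remains to prove the final assertion, which shows that (3) implies (1).

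Let $\Phi_0$ be the root system of $H_2(P_{K_0};\Z)$, and let $\Lambda$ be the lattice spanned by a smooth configuration in $P_{K_0}$. We claim that $\Phi_0\cap\Lambda_\Q\subset\Lambda$. If not, Lemma \ref{Reduction-Lemma} gives a $p$-divisible subconfiguration for which $\sum_i\varpi^{(i)}$ is a root.

If $p=2$, this subconfiguration has type $4A_1$. It lies in the double of $P_{K_0}$, which is a closed simply connected spin manifold, and this contradicts Lemma \ref{Rokhlin-Lemma}.

If $p=3$ or $p=5$, the subconfiguration and the new root span a root lattice of rank $6$ and discriminant $3$, or of rank $8$ and discriminant $1$. This lattice is $E_6$ or $E_8$. Root systems of type $A$ and $D$ have no subsystems of type $E$, so $K_0$ is $E_6$, $E_7$ or $E_8$. Then $P_{K_0}$ embeds in the K3 manifold, inside a neighborhood of a fiber of type $\wt E_8$. The image of our configuration contradicts Theorem \ref{K3-Theorem}(1). This proves the claim.

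It follows that the classes of the spheres form a base of the root system $\Phi_0\cap\Lambda_\Q$. Every base of the intersection of a root system with a linear subspace is contained in a base of the whole system \cite[Chapter~VI, \S1.7, Proposition~24]{Bourbaki}. The classes of the spheres are therefore part of a base of $\Phi_0$, and their graph is a full subgraph of $K_0$.
\end{proof}

\end{document}
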